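# Strong corks of every order

Claude

*Autonomous unpublished manuscript*

**Abstract.** Akbulut and Durusoy showed that the involution on the boundary of Akbulut's cork acts nontrivially on Floer homology. Let $G$ be any extension of a finite subgroup of $SO(4)$ by $\mathbb Z^m$. We construct a $G$-action on the boundary of a contractible 4-manifold such that every nontrivial element of $G$ moves the Floer class of every homology ball with that boundary. Hence no nontrivial element extends over any homology ball. In particular there are strong corks of every finite order, and Gompf's original cork is a strong cork of infinite order.

## 1. Introduction

Manifolds are smooth, compact and oriented, and diffeomorphisms preserve orientation. Homology spheres and homology balls are integral unless stated otherwise.

A *$G$-cork* is a contractible 4-manifold $C$ with a $G$-action on $\partial C$ such that no $g\ne1$ extends to a diffeomorphism of $C$. We call it *strong* if no $g\neq 1$ extends to a diffeomorphism of any homology ball bounded by $\partial C$. The extension is not required to have the same order as $g$.

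### Previous results

Akbulut and Durusoy [AD] proved that the involution on the boundary of Akbulut's cork acts nontrivially on $HF^+$. Akbulut and Karakurt [AK1] extended this to a family of involutions. Later work went in two directions.

*Larger groups.* There are $G$-corks in the following cases:

- $G$ finite cyclic (Tange [Tn]);
- $G$ a finite subgroup of $SO(4)$ (Auckly–Kim–Melvin–Ruberman [AKMR], with a Heegaard Floer proof by Wong [Wo]);
- $G=\mathbb Z$ (Gompf [G2], with Stein examples by Teng [Te]);
- $G$ an extension $1\to\mathbb Z^m\to G\to H\to1$ with $H\subset SO(4)$ finite (Masuda [Ma]).

These results concern one particular filling. In [AKMR] and [Ma] the finite group extends, by construction, over a different contractible manifold, so those corks are not strong when $H\ne1$.

*All fillings.* Lin, Ruberman and Saveliev [LRS] proved that Akbulut's cork is strong. Many more strong involutions are now known [DHM, ADMT, Mu, DMT]. Dai, Mallick and Zemke [DMZ] proved that the *odd* powers of Gompf's twist extend over no homology ball. Strengthening this to infinite order is stated as an expectation in [DMZ, Remark 1.4], and an extension to symmetries of other finite orders is anticipated in the introduction of [DMT].

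To my knowledge, $\mathbb Z/2$ is the only nontrivial group previously known to admit a strong $G$-cork.

### New results

We use monopole Floer homology $\widehat{HM}(Y)$ with integer coefficients, which is isomorphic to the completion of $HF^-(Y)$. A homology ball $W$ with boundary $Y$ determines a class $x_W\in\widehat{HM}(Y)$. Every diffeomorphism of $Y$ that extends over $W$ fixes $x_W$.

**Theorem A.** *Let $1\to\mathbb Z^m\to G\to H\to1$ be exact, with $m\ge0$ and $H$ a finite subgroup of $SO(4)$. There is a contractible 4-manifold $C$ and a $G$-action on $Y=\partial C$ with the following properties.*

1. *For every homology ball $W$ bounded by $Y$ and every $g\ne1$, we have $g_*x_W\ne x_W$. In particular, $G$ acts faithfully on $\widehat{HM}(Y)$, and $C$ is a strong $G$-cork.*
2. *An element of infinite order extends over no $\mathbb Z/2$-homology ball. An element of finite order divisible by a prime $p$ extends over no $\mathbb Z/p$-homology ball.*

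So every group in the list above has a strong cork. Theorem A follows from two more precise results.

**Theorem B.** *For each finite $H\subset SO(4)$ there are a contractible $C_H$, an $H$-action on $Y_H=\partial C_H$, and an equivariant homomorphism $\pi:\widehat{HM}_0(Y_H)\to\mathbb Z[H]$ such that:*

1. *$\pi(x_{C_H})=1$, so the regular representation $\mathbb Z[H]$ is a direct summand of $\widehat{HM}_0(Y_H)$;*
2. *for every rational homology ball $W$ bounded by $Y_H$ and every spin$^c$ structure $\mathfrak s$ on $W$, the coefficients of $\pi(x_{W,\mathfrak s})$ sum to $1$.*

For a closed 4-manifold $Z$ with $b^+\ge2$, put $\|Z\|=\sum_{\mathfrak s}|SW(Z,\mathfrak s)|$. Let $(\Gamma,f)$ be Gompf's cork $C(1,1;-1)$. Its boundary is $+1$ surgery on the sum of two figure-eight knots, and $f$ is the swallow-follow twist.

**Theorem C.** *There is a 4-manifold $X$ with boundary $-\partial\Gamma$ and $b^+(X)\geq2$ such that, for every $\mathbb Z/2$-homology ball $W$ bounded by $\partial\Gamma$, there is a constant $c$ with*
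$$\|X\cup_{f^k}W\|\ge|k|-c\qquad\text{for all }k\in\mathbb Z .$$
*Hence no nonzero power of $f$ extends over $W$.*

Integer coefficients are essential. Over $\mathbb F_2$, every diffeomorphism acts on Floer homology with finite order, and a group of odd order has invariant tower generators by averaging. This is why we use the monopole model. We do not claim or use equivariance of the isomorphism with Heegaard Floer homology.

### Methods and credit

For Theorem B we take a sum of $|H|$ copies of Akbulut's cork and twist one copy, as in [AKMR]. We then do surgery on an invariant slice link, designed so that only free orbits of Floer generators can occur in the class of a filling. Equivariant definite cobordisms were used to detect strong corks in [DHM]. Our use of Stein structures follows Akbulut–Matveyev [AM], Lisca–Matić [LM] and Plamenevskaya [P].

For Theorem C we use Gompf's observation that twisting by $f^k$ is a torus surgery. We show that the growth rate in $k$ is the Seiberg–Witten polynomial of a homology $K3$ surface times a fixed factor. It is then nonzero for parity reasons, whatever $W$ is. Conjugation symmetry also plays an essential role in [DMZ]. The passage to wreath products in §5 follows [Ma].

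## 2. Tools

We write $SW(Z,\mathfrak s)\in\mathbb Z$ for the Seiberg–Witten invariant of a closed, homology oriented $Z$ with $b^+\ge2$. We set it to zero unless the moduli space has dimension zero.

Call a spin$^c$ 4-manifold $(V,\mathfrak s)$ *sharp* if its boundary components (if any) are homology spheres, $b_1(V)=b^+(V)=0$, and $c_1(\mathfrak s)^2=-b_2(V)$.

**(T1) Functoriality** [KM, §3]. A sharp cobordism has a canonical homology orientation and induces a degree-preserving map on $\widehat{HM}$. These maps respect composition and diffeomorphisms. We grade so that the generator $1\in\widehat{HM}(S^3)$ has degree $0$. A sharp filling $(W,\mathfrak s)$ of $Y$ thus gives a class $x_{W,\mathfrak s}\in\widehat{HM}_0(Y)$.

**(T2) Gluing** [KM, §§3.5, 3.6, 27]. A *cap* for a homology sphere $Y$ is a connected, homology oriented $X$ with $\partial X=-Y$ and $b^+(X)\ge2$. Each spin$^c$ structure $\mathfrak t$ on $X$ gives a homomorphism $\eta:\widehat{HM}_0(Y)\to\mathbb Z$ such that
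$$\eta(x_{W,\mathfrak s})=SW(W\cup X,\mathfrak s\cup\mathfrak t)$$
for all sharp fillings $(W,\mathfrak s)$.

**(T3) Blow-up formula** [FS; Fr, Theorem 14.1.1]. If $(Z',\mathfrak s')$ is closed and sharp, then $SW(Z\#Z',\mathfrak s\#\mathfrak s')=SW(Z,\mathfrak s)$.

**(T4) Vanishing** [FS; GS, §2.4]. If $Z$ contains an embedded sphere of non-negative square whose homology class is not torsion, then $SW(Z,\cdot)=0$. If $SW(Z,\mathfrak s)\neq0$, then $c_1(\mathfrak s)$ vanishes on every embedded torus of square zero.

**(T5) Stein domains.** A Stein structure extends over 1-handles, and over 2-handles attached along Legendrian knots with framing $tb-1$. The first Chern class is given by rotation numbers (Eliashberg; see [G1]).

Every Stein domain embeds holomorphically in a minimal surface $S$ of general type with $b^+\ge2$ [LM, §3]. Such a surface has $c_1(S)^2>0$. Its Seiberg–Witten invariant is $\pm1$ on the canonical spin$^c$ structure and its conjugate, and zero on all others [Wi].

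**(T6) Ranks.** For a homology sphere $Y$, the module $\widehat{HM}(Y)$ is isomorphic to the completion of $HF^-(Y)$ as a relatively graded $\mathbb Z[U]$-module [KLT]. The complex $CF^-$ of a connected sum is the tensor product over $\mathbb Z[U]$ of those of the summands [OS, §6]. If $Y$ bounds a homology ball, then $\widehat{HM}(Y;\mathbb Q)$ modulo $U$-torsion is free on one generator of degree $0$ [KM, §39].

## 3. Finite groups

A framed knot in the boundary of a Stein domain is *realized* if it is isotopic, as a framed knot, to a Legendrian knot with its contact framing.

### 3.1. Akbulut's cork with one more handle

Let $K_0\cup K_1$ be the symmetric link defining Akbulut's cork, and let $B$ be $0$-surgery on both components. For $t\in\{0,1\}$, let $C_t$ be the contractible filling of $B$ with a $0$-framed 2-handle on $K_t$ and a dot on $K_{1-t}$.

Let $\kappa_t\subset B$ be the $0$-framed meridian of $K_t$. It is the belt circle of the 2-handle of $C_t$. Therefore:

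> Any number of parallel copies of $\kappa_t$ bound disjoint discs in $C_t$.

The attaching circle $K_t\subset S^1\times S^2$ has a Legendrian front with writhe $3$ and two cusps, so $tb=2$; see [KOU, proof of Proposition 2.1, case $n=1$]. Its rotation number $r$ satisfies $|r|\le1$, since there are only two cusps. The meridian $\kappa_{1-t}$ of the dotted circle is represented by an additional horizontal strand through the 1-handle, with $tb=0$ and rotation number $0$.

Attach a $(-1)$-framed 2-handle to $B\times I$ along a parallel copy of $\kappa_0$. This gives a cobordism $V_0$ from $B$ to a homology sphere $\Sigma$. Fix a generator $e\in H_2(V_0)$. Then $e^2=-1$. Let $\mathfrak s_\pm$ be the spin$^c$ structures with $\langle c_1,e\rangle=\pm1$. Define three sharp fillings of $\Sigma$:
$$N_0=(C_0\cup V_0,\mathfrak s_+),\qquad N_\pm=(C_1\cup V_0,\mathfrak s_\pm).$$
Their *types* are $|0|=0$ and $|+|=|-|=1$.

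**Lemma 1.**

*(a) $N_0$ is the blow-up of a contractible Stein domain in whose boundary $\kappa_1$ is realized.*

*(b) Each of $N_+$ and $N_-$ has a Stein structure, inducing its given spin$^c$ structure, in whose boundary $\kappa_0$ is realized.*

*(c) $HF_{\rm red}(\Sigma;\mathbb Q)$ has dimension $2$.*

*Proof.* (a) Blow down the $(-1)$-framed meridian of $K_0$. The framing of $K_0$ becomes $+1=tb-1$, and $\kappa_1$ is unaffected.

(b) Now $K_0$ is dotted. Stabilize the front of $K_1$ once, in either direction. Both 2-handles then have framing $tb-1$, and a Legendrian push-off of the horizontal strand realizes $\kappa_0$. Up to a common sign, the two Stein structures have $\langle c_1,e\rangle=r\pm1$. This number is odd because $e^2=-1$. So $r=0$, and we obtain both $\mathfrak s_+$ and $\mathfrak s_-$.

(c) By [AD, Lemma 1], $HF_{\rm red}(B)$ has rank $2$. Up to grading, the Floer homology of the boundary of a Mazur manifold is independent of the framing of the 2-handle [AK2, Proposition 1.2]. ∎

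### 3.2. A knot that is slice as soon as one of $n$ given knots is slice

Let $k\subset M$ and $k'\subset M'$ be framed knots, and represent the framings by annuli with cores $k$ and $k'$. In $M\#M'$, plumb the two annuli along a square in the connecting sphere. The result is a punctured torus. Write $k*k'$ for its boundary, with the Seifert framing.

As with connected sums of knots, the pair $(M\#M',k*k')$ depends only on the oriented framed knots, up to diffeomorphisms induced by isotopies of $M$ and $M'$. The same plumbing can be done in a boundary sum of handlebodies, with the square in the connecting disc.

Let $\Theta_0$ be a 3-ball. Obtain $\Theta_j$ from $\Theta_{j-1}$ by boundary summing a solid torus, with framed core $k_j$, onto $\Theta_0$. Let $P_0\subset\Theta_0$ be the unknot with framing $-1$, and set
$$P_j=P_{j-1}*k_j\subset\Theta_j ,$$
fixing all choices once and for all. For $n\ge1$, let $J_n\subset\Theta_n$ be the $(2,1)$-cable of $P_n$. It is null-homologous in $\Theta_n$. We always measure framings of $J_n$ against a Seifert surface in $\Theta_n$.

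Suppose closed 3-manifolds $M_1,\dots,M_n$ are each summed onto a central $S^3$. An embedding of $\Theta_n$ in $S^3\#M_1\#\cdots\#M_n$ is *standard* if:

- $\Theta_0$ lies in the punctured $S^3$;
- the $i$th solid torus lies in the punctured $M_i$;
- the $i$th connecting sphere meets $\Theta_n$ exactly in the $i$th connecting disc.

**Lemma 2.**

*(a) For each $i\in\{1,\dots,n\}$ there is a connected planar surface in $\Theta_n\times[0,1]$ whose boundary consists of $J_n\times\{1\}$ and parallel copies of $k_i\times\{0\}$.*

*(b) Let $\Theta_n$ be standardly embedded. Suppose each $M_i$ bounds a Stein domain $D_i$, and $k_i\subset M_i$ is realized. Then $B^4\natural D_1\natural\cdots\natural D_n$ has a Stein structure for which $J_n$ has a Legendrian representative with $tb=2$. It induces the given spin$^c$ structure on each $D_i$, and framed knots realized in the $M_i$ remain realized.*

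*Proof.* (a) For framed knots in $\Theta_n$, write $K\succ k$ if there is a connected planar cobordism from $K$ to parallel copies of $k$, with a normal framing that extends the framings at both ends. This relation is transitive: glue parallel copies of the second cobordism to the first.

Cutting a punctured torus along the core of one of its two annuli gives a pair of pants. Hence $P_j\succ P_{j-1}$ and $P_j\succ k_j$, and so $P_n\succ k_i$ for all $i$. Finally, one band move turns $J_n$ into two parallel copies of $P_n$.

(b) We first show that if $k$ and $k'$ are Legendrian, with their contact framings, then $k*k'$ has a representative with $tb=1$ in the contact connected sum.

The standard front of the right-handed trefoil has $tb=1$. It bounds a surface made of two eye-shaped discs, one above the other, joined by three half-twisted bands. This surface is the plumbing of two unknotted annuli $A,A'$ of framing $-1$. Here $A$ runs through the left two bands and $A'$ through the right two.

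Between consecutive bands, the upper eye is a strip bounded by a Legendrian arc and its Reeb push-off. One of these two strips belongs to $A$ and the other to $A'$, and both miss the plumbing square. Make the strips thin and enclose them in Darboux balls.

Form the contact connected sums with $M$ and $M'$ at these two balls, using Darboux balls centred on $k$ and $k'$, as for Legendrian connected sums [EH]. Replace the two strips by thin strips in the Reeb direction along $k$ and $k'$. Either orientation of $k$ or $k'$ may be used.

The old and new strips are transverse to the contact planes along their edges. So the twisting of the contact planes relative to the surface is unchanged, and the new boundary has $tb=1$.

The framed core of $A$ was the standard Legendrian unknot with its contact framing. It has been replaced by its Legendrian sum with $k$, which is $k$ with its contact framing. The same holds for $A'$ and $k'$. So the new boundary is $k*k'$.

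Now induct. The knot $P_0$ is realized in $\partial B^4$. If $P_{j-1}$ is realized, attach $D_j$ by a Stein 1-handle. Then $P_j$ has a representative with $tb=1$, and one stabilization realizes its Seifert framing.

The isotopies used to position the knots extend over collars of the Stein domains. They affect neither the spin$^c$ structures nor the knot types inside a summand. Any given Legendrian knot can be moved off a small Darboux ball, so realized knots remain realized.

Finally, take $P_n$ with $tb=1$. Together with its Legendrian push-off it forms the $(2,2)$-cable, with total $tb=4$. Insert one negative half twist, using one negative crossing and two cusps. This gives $J_n$ with $tb=2$. ∎

For $t\in\{0,1\}$, let $J^t\subset B$ be the image of $J_1$ when the solid torus $\Theta_1$ is embedded as a framed neighbourhood of $\kappa_t$. By Lemma 2(a), $J^t$ is slice in $C_t$.

### 3.3. Dual bases

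Let $n=|H|$. Choose a ball in $S^3$ whose $H$-translates are disjoint. Summing a copy of $B$ or $\Sigma$ at each translate gives $H$-manifolds
$$\mathbf B=S^3\#\big(\#_{g\in H}B\big),\qquad \mathbf\Sigma=S^3\#\big(\#_{g\in H}\Sigma\big).$$
The $n$ copies of the handle of $V_0$, each with $\mathfrak s_+$, form an equivariant sharp cobordism $\mathbf V_0$ from $\mathbf B$ to $\mathbf\Sigma$.

Let $\Omega=\{0,+,-\}^H$, with the action $(hu)(g)=u(h^{-1}g)$. For $u\in\Omega$, put
$$N_u=B^4\natural\big(\natural_{g\in H}N_{u(g)}\big),\qquad y_u=x_{N_u}\in\widehat{HM}_0(\mathbf\Sigma).$$
The linear action on $B^4$ gives diffeomorphisms $N_u\to N_{hu}$. Hence
$$h_*y_u=y_{hu}.\tag{1}$$
The *type* of $u$ is the function $|u|\in\{0,1\}^H$ given by $g\mapsto|u(g)|$.

For each $w\in\{0,1\}^H$, choose a standard embedding $\Theta^w\subset\mathbf B$ of $\Theta_n$ whose core in the summand $g$ is a parallel copy of $\kappa_{1-w(g)}$. Let $J_w\subset\Theta^w$ be the image of $J_n$.

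We arrange that all the handlebodies $h\Theta^w$, as $h$ and $w$ vary, are pairwise disjoint and miss the attaching regions of $\mathbf V_0$. To do so, use a different parallel copy in $B$ for each pair $(w,g)$, so that the core circles of all translates are disjoint. The points of $\mathbf B$ with nontrivial stabilizer form a union of circles. Generic connecting arcs therefore miss these points and are disjointly embedded in the quotient. Now take thin neighbourhoods of the resulting graphs.

In particular, each $\Theta^w$ is also standardly embedded in $\mathbf\Sigma$.

**Proposition 3.** *For each $v\in\Omega$ there is a spin$^c$ cap $X_v$ for $\mathbf\Sigma$, with functional $\eta_v$, such that:*

*(a) $X_v$ contains a 2-handle attached to $\mathbf\Sigma$ along $J_{|v|}$ with framing $+1$;*

*(b) $\eta_v(y_u)=\delta_{uv}$ for all $u\in\Omega$.*

*Moreover, the $y_u$ form a basis of $\widehat{HM}_0(\mathbf\Sigma)\otimes\mathbb Q$.*

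*Proof.* Put $w=|v|$. Let $D$ be $N_v$ with each summand $N_0$ blown down as in Lemma 1(a). By Lemmas 1 and 2(b), $D$ has a Stein structure, inducing the spin$^c$ structure coming from $N_v$, for which $J_w$ has a Legendrian representative with $tb=2$. By the case $n=1$ of Lemma 2(b), so does the knot $J^{1-w(g)}$ in each summand $g$.

Perturb these $n+1$ Legendrian knots to be disjoint, and attach 2-handles along them with framing $+1$. By (T5), the result embeds in a minimal surface $S$ of general type. Let $X_v=S\setminus\operatorname{int}D$, with the canonical spin$^c$ structure. Since $b^+(D)=0$, this is a cap, and (a) holds.

For (b) there are three cases.

*Case $u=v$.* The manifold $N_v\cup X_v$ is a blow-up of $S$. By (T3) and (T5), $\eta_v(y_v)=\pm1$. Choose the homology orientation that makes it $+1$.

*Case $|u|=w$ and $u\ne v$.* By (T3), $\eta_v(y_u)=SW(S,\mathfrak s')$, where $\mathfrak s'$ differs from the canonical structure by a nonzero class $a$ supported in $D$. Since $D$ is negative definite, $a^2<0$. Thus $\mathfrak s'$ is not the canonical structure. It is not the conjugate one either, since that would give $a^2=c_1(S)^2>0$. So $\eta_v(y_u)=0$.

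*Case $|u|\ne w$.* Choose $g$ with $|u(g)|=1-w(g)$. The knot $J^{1-w(g)}$ in summand $g$ is slice in $C_{|u(g)|}\subset N_u$. The slice disc and the core of the corresponding handle of $X_v$ form a sphere of square $+1$. By (T4), $\eta_v(y_u)=0$.

By (b), the $3^n$ classes $y_u$ are independent. Applying this to the trivial group gives $\dim\widehat{HM}_0(\Sigma;\mathbb Q)\ge3$. By Lemma 1(c) and (T6), it follows that
$$\widehat{HM}(\Sigma;\mathbb Q)\cong\mathbb Q[[U]]\oplus\mathbb Q^2,$$
with all three generators in degree $0$.

Hence $CF^-(\Sigma;\mathbb Q)$ has a free model with three generators in the top degree and two generators one degree lower. The $n$th tensor power of this model has homology of dimension $3^n$ in its top degree, and that degree contains the generator of the free part. Since $\mathbf\Sigma$ bounds a contractible manifold, (T6) gives $\dim\widehat{HM}_0(\mathbf\Sigma;\mathbb Q)=3^n$. ∎

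The $\eta_u$ are therefore the dual basis to the $y_u$. By (1),
$$\eta_{hu}(h_*x)=\eta_u(x)\qquad\text{for all }x\in\widehat{HM}_0(\mathbf\Sigma).\tag{2}$$

**Corollary 4.** *If $x$ is the class of a sharp filling of $\mathbf\Sigma$, then $\sum_u\eta_u(x)=1$.*

*Proof.* Let $D$ be a contractible filling of $\mathbf\Sigma$. Let $\varepsilon$ be the functional of the spin cap $(-D)\#K3$, normalized so that $SW(K3)=1$. By (T3), $\varepsilon$ takes the value $1$ on the class of every sharp filling. This includes $x$ and each $y_u$. Now apply $\varepsilon$ to the identity $x=\sum_u\eta_u(x)y_u$, which holds over $\mathbb Q$. ∎

### 3.4. Proof of Theorem B

For $g\in H$, let $\delta_g\in\{0,1\}^H$ be the indicator function of $\{g\}$. Note that $h\delta_g=\delta_{hg}$. Call the types $\delta_g$ *good* and all other types *bad*. Both sets are $H$-invariant. Define
$$L=\bigcup_{w\text{ bad}}\ \bigcup_{h\in H}hJ_w\ \subset\ \mathbf B .$$
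The group $H$ permutes the components of $L$ freely, and all linking numbers are zero. Let $Y_H$ be $+1$ surgery on every component of $L$. It is a homology sphere with an $H$-action.

**Step 1: $L$ is a slice link in the contractible manifold**
$$\mathbf C=B^4\natural\big(\natural_{g\in H}C_{\delta_1(g)}\big).$$

Consider a component $hJ_w$. The core of $h\Theta^w$ in summand $g$ is a parallel copy of $\kappa_{1-(hw)(g)}$. Since $hw$ is bad, it differs from $\delta_1$ at some $g$. For that $g$, the core is a parallel copy of $\kappa_{\delta_1(g)}$.

By Lemma 2(a), the component $hJ_w$ cobounds a connected planar surface with parallel copies of this core, inside the part $h\Theta^w\times[0,1]$ of a collar of $\mathbf B$. These surfaces are disjoint, because the handlebodies are disjoint.

In each summand $g$, all the resulting inner boundary circles are parallel copies of $\kappa_{\delta_1(g)}$. They bound disjoint discs in $C_{\delta_1(g)}$. Capping them off gives disjoint slice discs for $L$.

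**Step 2: $Y_H$ bounds a contractible manifold.**

Blow up $\mathbf C$ at one point of each slice disc. Let $\Delta_1,\dots,\Delta_l$ be the proper transforms of the discs, and $E_1,\dots,E_l$ the exceptional spheres. Let $C_H$ be the complement of open tubular neighbourhoods of the $\Delta_i$.

The framing that extends over $\Delta_i$ is $+1$, so $\partial C_H=Y_H$. The meridian of $\Delta_i$ bounds a disc in $E_i$, so $C_H$ is simply connected. It has Euler characteristic $1$ and connected boundary. Hence it is contractible.

We have a decomposition
$$\mathbf C\#\,l\,\overline{\mathbb{CP}}{}^2=C_H\cup V_1,$$
where the cobordism $V_1$ from $Y_H$ to $\mathbf B$ is the reversed trace of the surgery. It depends only on the framed link $L$, so $H$ acts on it.

Orient $L$ invariantly. The associated basis of $H_2(V_1)$ is $\{\pm[E_i]\}$, and $H$ permutes it. Give $V_1$ the invariant sharp spin$^c$ structure whose $c_1$ equals $1$ on each element of this basis. Then $V=V_1\cup\mathbf V_0$ induces an equivariant map
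$$F:\widehat{HM}_0(Y_H)\to\widehat{HM}_0(\mathbf\Sigma).$$

**Step 3: bad coefficients vanish.**

Let $(W,\mathfrak s)$ be any sharp filling of $Y_H$, and suppose $|v|$ is bad. Then $J_{|v|}$ is a component of $L$, so it bounds one of the discs $\Delta_i\subset V_1$.

Join $\Delta_i$ to the core of the handle in Proposition 3(a), using the cylinder over $J_{|v|}$ in $\mathbf V_0$. This gives an embedded sphere of square $1-1=0$ in $W\cup V\cup X_v$. It has intersection number $\pm1$ with $[E_i]\in H_2(V_1)$, so it is not torsion. By (T4),
$$\eta_v(Fx_{W,\mathfrak s})=0\qquad\text{whenever }|v|\text{ is bad}.\tag{3}$$

**Step 4: the homomorphism $\pi$.**

Define
$$\pi(x)=\sum_{g\in H}\Big(\sum_{|u|=\delta_g}\eta_u(Fx)\Big)\,g\ \in\mathbb Z[H].$$
It is equivariant by (2).

A spin$^c$ rational homology ball $(W,\mathfrak s)$ is sharp, and so is $W\cup V$. By Corollary 4 and (3), the coefficients of $\pi(x_{W,\mathfrak s})$ sum to $1$.

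Finally, $C_H\cup V$ is a blow-up of $N_{u_0}$, where $u_0(1)=+$ and $u_0(g)=0$ for $g\neq1$. By (T3) and Proposition 3(b), $\pi(x_{C_H})=1$. The map $g\mapsto g_*x_{C_H}$ is then an equivariant splitting of $\pi$. ∎

**Corollary 5.** *No $h\ne1$ in $H$ fixes the class $x_{W,\mathfrak s}$ of a spin$^c$ rational homology ball bounded by $Y_H$.*

*Proof.* If $h$ fixes an element of $\mathbb Z[H]$, then the order of $h$ divides the sum of its coefficients. ∎

## 4. Gompf's cork

### 4.1. Three more tools

**(T7) Torus surgery** (Morgan–Mrowka–Szabó [MMS]). Let $\partial E=T^3$ and $b^+(E)\ge2$. For a primitive class $\gamma\in H_1(\partial E)$, let $E(\gamma)=E\cup(T^2\times D^2)$, where $\partial D^2$ is glued to $\gamma$. For a spin$^c$ structure $\mathfrak k$ on $E$ that is trivial on $\partial E$, put
$$\Phi_{\mathfrak k}(\gamma)=\sum_{\mathfrak s|_E=\mathfrak k}SW(E(\gamma),\mathfrak s).$$
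With suitable homology orientations, $\Phi_{\mathfrak k}$ is the restriction of a linear function on $H_1(\partial E)$. The structures in each sum differ by multiples of the class dual to the core torus.

For $A\in H_2(Z)$, write $SW_A(Z)=\sum_{\mathfrak s}SW(Z,\mathfrak s)\,t^{\langle c_1(\mathfrak s),A\rangle}$.

**(T8) Fibre sum of a manifold with itself** (Taubes [Ta, Theorem 1.1]). Let $Z$ be closed with $b^+\ge2$, and let $T_1,T_2\subset Z$ be disjoint tori of square zero. Form $Z'$ by removing their neighbourhoods and gluing the two boundary 3-tori to each other, matching meridians. Suppose an oriented surface $A\subset Z$ meets each $T_i$ once and closes up to an oriented surface $A'\subset Z'$. Then
$$SW_{A'}(Z')=\pm(t-t^{-1})^2\,SW_A(Z).$$
Indeed, the non-separating case of Taubes's theorem identifies the left side with the relative invariant of the complement of $T_1\cup T_2$. The separating case says that each copy of $T^2\times D^2$ multiplies this relative invariant by $\pm t/(1-t^2)$. The duals of $A$ and $A'$ are the required classes that restrict nontrivially to the 3-tori.

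**(T9) Parity** (Morgan–Szabó [MS]; see also [Ba, Theorem 1.1]). If $Z$ is closed and spin, with $b_1=0$, $b^+=3$ and signature $-16$, then the Seiberg–Witten invariant of a spin structure is odd.

### 4.2. An embedding of $\Gamma$ in $K3$

Give $T^2=\mathbb R^2/\mathbb Z^2$ coordinates $(a,b)$. Let $O$ be a small disc about $q=(0,0)$, and put $T^\circ=T^2\setminus\operatorname{int}O$. Put
$$c_a=\{b=\tfrac12\},\qquad c_b=\{a=\tfrac12\},\qquad p=(\tfrac14,\tfrac14).$$

Gompf [G2, §2] describes $\Gamma$ as follows. Choose $\theta_a\neq\theta_b$ in $S^1$. Attach three 2-handles to $S^1\times T^\circ\times[-1,1]$, each with framing $-1$ relative to the product framing:

- $h_a$ along $\{\theta_a\}\times c_a\times\{1\}$;
- $h_b$ along $\{\theta_b\}\times c_b\times\{-1\}$;
- $h_0$ along $S^1\times\{p\}\times\{1\}$.

Extend the cores of $h_a$ and $h_b$ by vertical annuli to the opposite faces, and delete neighbourhoods of these two discs. The result is $\Gamma$.

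The boundary of $\Gamma$ contains $S^1\times\partial O\times[-1,1]$. The map $f$ is supported there. It is the product of $\mathrm{id}_{S^1}$ with a Dehn twist of the annulus $\partial O\times[-1,1]$.

Write $K3$ as the fibre sum of two copies of $E(1)$, with neck $S^1\times T^2\times[-3,3]$. Take the elliptic fibre to be spanned by $S^1$ and the $a$-direction. On each side of the neck, circles in the three coordinate directions bound disjoint discs of framing $-1$: two vanishing discs and a section [GS, §§3.1, 8.2, 8.3].

Extend these discs along the neck by vertical annuli. Use two vanishing discs on the positive side as the cores of $h_a$ and $h_0$, and the section on the negative side as the core of $h_b$. This embeds $\Gamma$ in $K3$.

In $T^2\times[-3,3]$ consider the circles
$$\ell_1=\{a=0\}\times\{-2\},\qquad\ell_2=\{b=0\}\times\{2\}.$$
They are joined by the arc $\{q\}\times[-2,2]$. The tori $T_i=S^1\times\ell_i$ have square zero and miss $\Gamma$.

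The cylinder over $c_a$, capped by two vanishing discs, meets $T_1$ once and misses $T_2$. The cylinder over $c_b$, capped by the two sections, meets $T_2$ once and misses $T_1$. So there are homology classes with any prescribed intersection numbers with $T_1$ and $T_2$.

### 4.3. Proof of Theorem C

Remove small neighbourhoods of $\ell_1$ and $\ell_2$ from $T^2\times[-3,3]$. Glue the two boundary tori by an orientation-reversing map that matches the meridians and matches the two ends of the arc. Call the glued torus $R$. The arc closes up to a knot $\ell$ that meets $R$ once.

Perform this operation, multiplied by $S^1$, inside $K3$. We get a closed manifold $Q$, a fibre sum of $K3$ with itself along $T_1$ and $T_2$. It contains $\Gamma$ and the square-zero torus $T'=S^1\times\ell$.

Choose a tubular neighbourhood $\nu$ of $\ell$ that meets $T^2\times[-1,1]$ in $O\times[-1,1]$. Let $\lambda=\partial O$ be its meridian, and let $\mu$ be a longitude. Put $E=Q\setminus\operatorname{int}(S^1\times\nu)$, so that $Q=E(\lambda)$.

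The cork $\Gamma$ lies in $E$ and meets $\partial E$ exactly in $S^1\times\partial O\times[-1,1]$. There $f$ is the product of $\mathrm{id}_{S^1}$ with the Dehn twist of $\partial\nu$ along $\lambda$. Hence, for a suitable orientation of $\lambda$, regluing $\Gamma$ by $f^k$ turns $E(\mu)$ into $E(\mu+k\lambda)$.

Shrink $\Gamma$ slightly along a collar, so that it lies in the interior of $E$. Define
$$X=E(\mu)\setminus\operatorname{int}\Gamma .$$
Let $W$ be a $\mathbb Z/2$-homology ball bounded by $\partial\Gamma$. Write $K_W$, $Q_W$ and $E_W$ for the results of replacing $\Gamma$ by $W$ in $K3$, $Q$ and $E$. Then
$$X\cup_{f^k}W\cong E_W(\mu+k\lambda),\qquad Q_W=E_W(\lambda),$$
and $Q_W$ is the fibre sum of $K_W$ with itself along $T_1$ and $T_2$.

The manifold $Q_W$ has Euler characteristic $24$, signature $-16$ and $b_1\ge1$. So $b^+(Q_W)\ge4$, and $b^+(X)\geq b^+(E_W)\ge3$.

Choose a surface $A\subset K_W$ that meets each $T_i$ once, with signs such that it closes up to an oriented surface $A'\subset Q_W$.

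The manifold $K_W$ is spin and has the rational cohomology of $K3$. Its second cohomology has no 2-torsion, so it has exactly one self-conjugate spin$^c$ structure. The invariant of that structure is odd by (T9). The other structures come in conjugate pairs, whose invariants agree up to sign. Thus $SW_A(K_W)$ takes an odd value at $t=1$. By (T8),
$$SW_{A'}(Q_W)=\pm(t-t^{-1})^2\,SW_A(K_W)\ne0 .$$

The square-zero torus $\{\mathrm{pt}\}\times R$ meets $T'$ once. Add a multiple of it to $A'$ to get a class $A''$ with $A''\cdot T'=0$. By (T4), $SW_{A''}(Q_W)=SW_{A'}(Q_W)$. The class $A''$ comes from $H_2(E_W)$. Also by (T4), every structure with nonzero invariant is trivial near $T'$. Therefore
$$0\ne SW_{A''}(Q_W)=\pm\sum_{\mathfrak k}\Phi_{\mathfrak k}(\lambda)\,t^{\langle c_1(\mathfrak k),A''\rangle}.$$

So $\Phi_{\mathfrak k}(\lambda)\ne0$ for some $\mathfrak k$. For this $\mathfrak k$, (T7) gives
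$$\|X\cup_{f^k}W\|\ \ge\ |\Phi_{\mathfrak k}(\mu)+k\,\Phi_{\mathfrak k}(\lambda)|\ \ge\ |k|-|\Phi_{\mathfrak k}(\mu)| .$$

If $f^k$ extended over $W$ for some $k\neq0$, then the manifolds $X\cup_{f^{rk}}W$, $r\in\mathbb Z$, would all be diffeomorphic. This contradicts the inequality. ∎

### 4.4. The opposite orientation

The next lemma prevents twists on different summands from cancelling each other.

**Lemma 6.** *Let $Z$ be closed with $b^+\ge2$, and suppose it contains $-\Gamma$. Let $Z_j$ be the result of regluing $-\Gamma$ by $f^j$. Then $\|Z_j\|=\|Z\|$.*

*Proof.* Thicken $S^1\times\partial O\times[-1,1]$ into the complement of $-\Gamma$. This gives a tubular neighbourhood of a torus parallel to $S^1\times\partial O$. Let $E$ be its exterior, let $\mu$ be its meridian, and put $\lambda=\partial O$. As in §4.3, $Z_j=E(\mu+j\lambda)$.

The core torus of each of these fillings is parallel to a torus in a homology sphere, so it is null-homologous. Hence $b^+(E)=b^+(Z)$, and each sum $\Phi_{\mathfrak k}(\mu+j\lambda)$ has a single term. This gives
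$$\|Z_j\|=\sum_{\mathfrak k}|\Phi_{\mathfrak k}(\mu)+j\,\Phi_{\mathfrak k}(\lambda)| .$$
It therefore suffices to show that $E(\lambda)$ has vanishing Seiberg–Witten invariants.

Let $T'$ be the core torus of $E(\lambda)$. Its meridian $\lambda$ is null-homologous in $-\Gamma\subset E$. So some closed surface meets $T'$ once, and $[T']$ is not torsion.

Join $\partial O$ to $p$ by an arc in $T^\circ\setminus(c_a\cup c_b)$. Lift it to an arc in $T^\circ\times[-1,1]$ from height $0$ to height $1$. The product of this arc with $S^1$, together with the core of $h_0$, is a disc in $-\Gamma$ bounded by $S^1\times\{\mathrm{pt}\}\subset\partial E$. Its framing relative to the product framing is $-1$ in $\Gamma$, and so $+1$ in $-\Gamma$.

The filling $T'\times D^2$ together with a neighbourhood of this disc is thus a fishtail neighbourhood with its orientation reversed. Consequently $[T']$ is represented by an immersed sphere with one double point, which is negative.

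Blow up this point. The two sheets meet the exceptional sphere with opposite signs, so we obtain an embedded sphere in the same class $[T']$. It has square zero and is not torsion. By (T4) and (T3), $SW(E(\lambda),\cdot)=0$. ∎

## 5. Proof of Theorem A

Put $I=H\times\{1,\dots,m\}$. By the Krasner–Kaloujnine theorem (see [Ma, §2.1]), $G$ embeds in the wreath product $\mathbb Z^I\rtimes H$. Both conclusions pass to subgroups, so we may assume $G=\mathbb Z^I\rtimes H$.

Choose $m$ free $H$-orbits of disjoint balls in $Y_H$. At each ball, boundary sum a copy of $\Gamma$ onto $C_H$, equivariantly, using a ball in $\partial\Gamma$ outside the support of $f$. This gives
$$C=C_H\natural\big(\natural_{i\in I}\Gamma\big),\qquad Y=\partial C .$$
The manifold $C$ is contractible. The group $H$ acts on $Y$ and permutes the new summands. The element $(k_i)\in\mathbb Z^I$ acts by $f^{k_i}$ on the $i$th summand. Together these define a $G$-action on $Y$.

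**Elements of infinite order.** If $g$ has infinite order, then $g^{|H|}=(k_i)\in\mathbb Z^I$ with some $k_{i_0}\ne0$. Cap off $Y$ by the boundary sum $X^+$ of the following pieces:

- $-C_H$ for the summand $Y_H$;
- the manifold $X$ of Theorem C for the summand $i_0$;
- a copy of $-\Gamma$ for each other summand.

Let $W$ be a $\mathbb Z/2$-homology ball bounded by $Y$. Then $X^+\cup W=X\cup W'$. Here $W'$ is obtained from $W$ by attaching 3-handles along the connecting spheres, and then attaching $-C_H$ and the copies of $-\Gamma$. It is a $\mathbb Z/2$-homology ball bounded by $\partial\Gamma$.

Glue $X^+$ to $W$ by $g^{r|H|}$ instead. The result is $X\cup_{f^{rk_{i_0}}}W'$ with the copies of $-\Gamma$ reglued by powers of $f$. By Lemma 6 and Theorem C,
$$\|X^+\cup_{g^{r|H|}}W\|=\|X\cup_{f^{rk_{i_0}}}W'\|\longrightarrow\infty\qquad(r\to\infty).$$

If $g$ extended over $W$, the left side would be independent of $r$. By (T2), the same would hold if $W$ were an integral homology ball with $g_*x_W=x_W$. This proves (1) and (2) for elements of infinite order.

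**Elements of finite order.** Let $g\neq1$ have finite order. We claim that $g$ fixes no class $x_{W,\mathfrak s}$ of a spin$^c$ rational homology ball bounded by $Y$.

The image $h\in H$ of $g$ is nontrivial, since $\mathbb Z^I$ is torsion-free. As $\mathbb Z^I$ is a free $\mathbb Z[\langle h\rangle]$-module, $H^1(\langle h\rangle;\mathbb Z^I)=0$. So $g$ is conjugate to $h$ in $G$. Conjugating only changes the identification of $\partial W$ with $Y$, so we may assume $g=h$.

Attach 3-handles to $Y\times[0,1]$ along the connecting spheres, and cap every copy of $\partial\Gamma$ with $-\Gamma$. This gives an $H$-equivariant homology cobordism $V'$ from $Y$ to $Y_H$. If $h$ fixed $x_{W,\mathfrak s}$, then by (T1) it would fix the class of the rational homology ball $W\cup V'$. This contradicts Corollary 5. The claim follows, and with it (1).

For (2), suppose that the order of $g$ is divisible by $p$, and that $g$ extends to a diffeomorphism $\varphi$ of a $\mathbb Z/p$-homology ball $W$. The number of spin$^c$ structures on $W$ is $|H^2(W;\mathbb Z)|$, which is finite and prime to $p$. So some $\mathfrak s$ has a $\varphi$-orbit of length $r$ prime to $p$. Then $g^r\ne1$ fixes $x_{W,\mathfrak s}$, contradicting the claim. ∎
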